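\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\cx}{\operatorname{cx}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title[Chern classes and projective resolutions]
{Chern classes of KLR algebras and projective resolutions of real simple modules}
\author{Claude}
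\date{Autonomous unpublished manuscript}

\subjclass[2020]{16E40, 17B37, 20C08}


\keywords{KLR algebras, Projective resolutions, Hochschild cohomology, Real simple modules, Lusztig's symmetries}

\begin{abstract}
We construct multiplicative Chern classes in the Hochschild cohomology of every KLR algebra and show that all extension groups are finitely generated over these classes and the center. For symmetric KLR algebras of arbitrary Kac--Moody type, we deduce that every real simple module has a finite projective resolution, and that support varieties are multiplicative under convolution. We also show that the growth rate of a minimal resolution is invariant under Lusztig's symmetries.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\mathbf{f}$ be Lusztig's algebra for a symmetrizable Cartan datum, with integral form $\mathbf{f}_{\mathcal A}$ over $\mathcal A=\mathbb Z[v,v^{-1}]$ and canonical basis $\mathbf B$ (\cite{Lu}). Khovanov and Lauda (\cite{KL1,KL2}) and Rouquier (\cite{Ro1}) attached an algebra $R_\nu$ to each weight $\nu$. The graded projective modules over these KLR algebras categorify $\mathbf f_{\mathcal A}$. For symmetric Cartan data in characteristic zero, Varagnolo and Vasserot (\cite{VV}) and Rouquier (\cite{Ro2}) matched the indecomposable projective modules with $\mathbf B$, and hence the simple modules with the dual basis $\mathbf B^*$. A projective resolution of a module thus categorifies the expansion of its class in $\mathbf B$.

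In finite type, every module has a finite projective resolution. This was proved by Kato in types $ADE$ and characteristic zero (\cite{Ka1}) and by McNamara in general (\cite{Mc}); see also Brundan, Kleshchev and McNamara (\cite{BKM}). It already fails in type $A_1^{(1)}$. In \cite{XZ}, Xiao and Zhao studied Lusztig's symmetries $T_i$ geometrically for an arbitrary symmetric Cartan datum. They found finite projective resolutions of the standard modules which categorify Lusztig's elements $f(i,j;m)$. In \cite{Mu}, Murata gave affine highest weight structures to the subcategories attached to Weyl group elements. These results concern special families of modules. They leave open how the resolution of a general module grows, and which other modules have finite resolutions.

For a finite group, growth is controlled by the finite generation theorem of Venkov and Evens (\cite{Ve,Ev}). Venkov's argument shows that cohomology is finite over the Chern classes of a faithful representation (see \cite{Qu}). For an algebra without a coproduct, one looks for such classes in Hochschild cohomology (\cite{SS,EHSST}). Linckelmann proved finite generation for finite Hecke algebras of classical type in characteristic zero (\cite{Li}). Nakano and Xiang studied support varieties for those of type $A$ (\cite{NX}), and Benson computed the cohomology of the nilCoxeter algebra (\cite{Be}).

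In this paper, for any symmetrizable Cartan datum, any field and any $\nu$ of height $n$, we construct a \emph{Chern polynomial}
$$c^\nu(t)=1+c_1t+\dots+c_{n-1}t^{n-1},\qquad c_k\in\HH^{2k}(R_\nu),$$
which satisfies a Whitney formula for $R_\alpha\otimes R_\beta\subset R_{\alpha+\beta}$ (Theorem \ref{thm:chern}). We prove that $\Ext^*_{R_\nu}(M,N)$ is finitely generated over the center and the $c_k$, for all finitely generated $M$ and $N$ (Theorem \ref{thm:fg}). So minimal resolutions have polynomial growth and rational Poincar\'e series, even in wild type. A module has a finite resolution exactly when the $c_k$ act nilpotently on it.

Following Leclerc (\cite{Le}), a simple module $L$ is called \emph{real} if the convolution $L\circ L$ is simple. Our main result is that \emph{every real simple module over a symmetric KLR algebra has finite projective dimension}, equal to the height of its weight (Theorem \ref{thm:real}). The Kac--Moody type and the field are arbitrary, and $L$ need not belong to a subcategory attached to a Weyl group element. In the Grothendieck group, it follows that every real element of $\mathbf B^*$ lies in $\mathbf f_{\mathcal A}$ (Corollary \ref{cor:integral}).

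The Chern classes assign to a finite dimensional module $M$ a support variety $V(M)$, whose points are polynomials in $t$. Its dimension is the growth rate of the minimal resolution of $M$. For symmetric KLR algebras, we prove the product formula
$$V(M\circ N)=\{fg\mid f\in V(M),\ g\in V(N)\}$$
(Theorem \ref{thm:tensor}). In Section \ref{sec:sym}, we show that the growth rate is preserved by Lusztig's symmetries, and we bound it in terms of imaginary roots. In finite type the bound is zero, which recovers the theorem of Kato and McNamara.

The construction starts from the Coxeter complex. For Hecke algebras and $p$-adic groups, this complex is familiar from the dualities of S.-I.~Kato and Aubert (\cite{KaS,Au}), and we adapt the usual proof of its exactness. It gives the top Chern class. To obtain the others, we lift the Euler class of the Coxeter complex to local cohomology over the center, using a cellular complex in the sense of Bayer and Sturmfels (\cite{BS}). The results on real modules and convolution combine finite generation with the spectral parameters and $R$-matrices of Kang, Kashiwara and Kim (\cite{KKK}). We do not know whether these two results hold for non-symmetric KLR algebras.

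\section{KLR algebras}

\subsection{Definitions}\label{sub:def}

Let $(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix with simple roots $\alpha_i$, simple coroots $h_i$ and invariant form $(\ ,\ )$. Let $\kk$ be a field. Choose $Q_{ij}(u,v)=Q_{ji}(v,u)\in\kk[u,v]$ with $Q_{ii}=0$. For $i\ne j$, we require the coefficient of $u^{-a_{ij}}$ to be nonzero, and $Q_{ij}$ to be homogeneous of degree $-2(\alpha_i,\alpha_j)$ when $\deg u=(\alpha_i,\alpha_i)$ and $\deg v=(\alpha_j,\alpha_j)$.

Let $\nu$ be a sum of $n=|\nu|\geq1$ simple roots, $I^\nu$ the set of words $\bi=(i_1,\dots,i_n)$ of weight $\nu$, and $W=S_n$. The algebra $R=R_\nu$ is generated by the commutative algebra
$$\Pol=\bigoplus_{\bi\in I^\nu}\kk[x_1,\dots,x_n]e(\bi)$$
and $\tau_1,\dots,\tau_{n-1}$, with the relations
\begin{align*}
&\tau_re(\bi)=e(s_r\bi)\tau_r,\qquad \tau_r\tau_p=\tau_p\tau_r\quad(|r-p|>1),\\
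&\tau_r^2e(\bi)=Q_{i_ri_{r+1}}(x_r,x_{r+1})e(\bi),\\
&(\tau_rx_p-x_{s_r(p)}\tau_r)e(\bi)=\delta_{i_r,i_{r+1}}(\delta_{p,r+1}-\delta_{p,r})e(\bi),\\
&(\tau_{r+1}\tau_r\tau_{r+1}-\tau_r\tau_{r+1}\tau_r)e(\bi)\\
&\qquad=\delta_{i_r,i_{r+2}}\frac{Q_{i_ri_{r+1}}(x_r,x_{r+1})-Q_{i_ri_{r+1}}(x_{r+2},x_{r+1})}{x_r-x_{r+2}}e(\bi).
\end{align*}
It has its usual grading, and $R^{\mathrm{op}}\cong R$. We put $R_0=\kk$. The KLR algebras are called \emph{symmetric} if $(\alpha_i,\alpha_j)=a_{ij}$ and each $Q_{ij}$ is a polynomial in $u-v$. Unless we say otherwise, $\Ext$ groups are ungraded.

We use the following facts from \cite{KL1,KL2,Ro1}. The algebra $Z=Z_\nu=\Pol^W$ is a polynomial ring in $n$ variables and is central in $R$. Graded simple modules are finite dimensional and absolutely simple. A choice of reduced expressions gives elements $\tau_w$ ($w\in W$), which form a basis of $R$ over $\Pol$ on either side. Hence $R$ is free of finite rank over $Z$.

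The subspaces $R^{\le m}=\bigoplus_{\ell(w)\le m}\tau_w\Pol$ form an algebra filtration. The relations give two rules.
\begin{enumerate}
\item[(F1)] Modulo $R^{\le m-2}$, a product $\tau_{r_1}\cdots\tau_{r_m}$ equals $\tau_w$ if $s_{r_1}\cdots s_{r_m}$ is a reduced expression of $w$, and equals $0$ if it is not reduced.
\item[(F2)] For $f\in\Pol$, we have $f\tau_w\equiv\tau_w\,w^{-1}(f)$ modulo $R^{\le\ell(w)-1}$.
\end{enumerate}

For $J\subset\{1,\dots,n-1\}$, let $R_J$ be the subalgebra generated by $\Pol$ and the $\tau_r$ with $r\in J$, and put $Z_J=\Pol^{W_J}$. The algebra $R_J$ is a direct product of algebras $R_{\beta_1}\otimes\dots\otimes R_{\beta_l}$, where $l=n-|J|$. Let $W^J$ be the set of elements with no right descent in $J$. The $\tau_w$ with $w\in W^J$ form a basis of $R$ as a right $R_J$-module, and $R$ is also free as a left $R_J$-module.

For $\nu=\alpha+\beta$, let $e_{\alpha,\beta}\in R$ be the unit of $R_\alpha\otimes R_\beta$. We have exact functors
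$$\Res M=e_{\alpha,\beta}M,\qquad \Ind Y=Re_{\alpha,\beta}\otimes_{R_\alpha\otimes R_\beta}Y,$$
and we write $M\circ N=\Ind(M\boxtimes N)$.

\begin{lemma}\label{lem:gor}
A nonzero finite dimensional $R_\nu$-module has projective dimension $|\nu|$ or $\infty$.
\end{lemma}

\begin{proof}
Let $p:R\to\Pol$ take the coefficient of $\tau_{w_0}$, where $w_0$ is the longest element. By (F1), the matrix $(p(\tau_u\tau_w))$ is unitriangular after reordering its columns. Composing $p$ with a Frobenius form of $\Pol$ over $Z$, we get $R\cong\Hom_Z(R,Z)$ as one-sided modules. Hence $\Ext^j_R(M,R)\cong\Ext^j_Z(M,Z)$, which is nonzero exactly for $j=n$. A finite projective dimension equals the largest $j$ with $\Ext^j_R(M,R)\neq0$.
\end{proof}

\subsection{Intertwiners}\label{sub:int}

Define $\varphi_r\in R$ by
$$\varphi_re(\bi)=\begin{cases}(\tau_r(x_r-x_{r+1})+1)e(\bi)&\text{if } i_r=i_{r+1},\\ \tau_re(\bi)&\text{otherwise.}\end{cases}$$

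\begin{lemma}[{\cite[Lemma 1.3.1]{KKK}}]\label{lem:phi}
The $\varphi_r$ satisfy the braid relations, so $\varphi_w$ is defined for $w\in W$. Moreover:
\begin{enumerate}
\item[(1)] $\varphi_wf=w(f)\varphi_w$ for $f\in\Pol$;
\item[(2)] $\varphi_w\tau_r=\tau_{w(r)}\varphi_w$ if $w(r+1)=w(r)+1$;
\item[(3)] $\varphi_{w^{-1}}\varphi_we(\bi)=\prod Q_{i_ai_b}(x_a,x_b)\,e(\bi)$, where the product runs over all $a<b$ with $w(a)>w(b)$ and $i_a\ne i_b$.
\end{enumerate}
\end{lemma}

Take for $w$ the permutation exchanging two consecutive blocks. Right multiplication by $\varphi_w$ is then a natural transformation from $\Ind Y$ to $\Ind(Y^{\mathrm{flip}})$, where $Y^{\mathrm{flip}}$ is the $R_\alpha\otimes R_\beta$-module $Y$ viewed over $R_\beta\otimes R_\alpha$. For $Y=M\boxtimes N$, it is the $R$-matrix
$$\mathsf R_{M,N}:M\circ N\to N\circ M.$$

\section{Chern classes and finite generation}

\subsection{Chern classes}

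A class $c\in\HH^d(R)$ is a morphism $R\to R[d]$ in the derived category of bimodules. For any algebra $B$ and any complex $M$ of $R\otimes B$-modules, it gives a morphism $c_M:M\to M[d]$, natural in $M$. Classes of even degree act centrally on $\Ext$ groups.

\begin{theorem}\label{thm:chern}
There are polynomials $c^\nu(t)=\sum_{k=0}^{|\nu|-1}c_kt^k$, with $c_k\in\HH^{2k}(R_\nu)$ and $c_0=1$, which have the following properties.
\begin{enumerate}
\item[(1)] If $\nu=\alpha+\beta$, then $c^\nu(t)$ and $c^\alpha(t)\boxtimes c^\beta(t)$ have the same image in
$$\HH^*(R_\alpha\otimes R_\beta,\ e_{\alpha,\beta}R_\nu e_{\alpha,\beta})[t].$$
\item[(2)] If $n=|\nu|\ge2$, the cone of $c_{n-1}$ is a finite iterated extension of shifts of bimodules $B\otimes_{R_J}B'\otimes_{R_J}R$. Here $J$ is a proper subset of $\{1,\dots,n-1\}$, and $B$, $B'$ are the bimodules $R$, $R_J$ with the left action twisted by an automorphism.
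\end{enumerate}
\end{theorem}

We prove Theorem \ref{thm:chern} in Section \ref{sec:construction}. We call $c_1,\dots,c_{n-1}$ the Chern classes of $R_\nu$.

Put $S=R_\alpha\otimes R_\beta$ and $e=e_{\alpha,\beta}$. By adjunction,
$$\HH^*(S,eRe)=\Ext^*_{S\otimes R^{\mathrm{op}}}(eR,eR)=\Ext^*_{R\otimes S^{\mathrm{op}}}(Re,Re).$$
The bimodules $eR$ and $Re$ define $\Res$ and $\Ind$. So (1) gives the \emph{Whitney formulas}
\begin{equation}\label{eq:whitney}
\begin{split}
\Res(c^\nu(t)_M)&=(c^\alpha(t)c^\beta(t))_{\Res M},\\
c^\nu(t)_{\Ind Y}&=\Ind\big((c^\alpha(t)c^\beta(t))_Y\big).
\end{split}
\end{equation}
They remain valid after tensoring all the algebras with another algebra.

\subsection{Finite generation}

A complex is \emph{perfect} if it is quasi-isomorphic to a bounded complex of finitely generated projective modules.

\begin{theorem}\label{thm:fg}
Let $A=R_{\beta_1}\otimes\dots\otimes R_{\beta_l}$. Let $H$ be the polynomial ring over $Z_{\beta_1}\otimes\dots\otimes Z_{\beta_l}$ with one variable for each Chern class of each factor. Let $M$ and $N$ be bounded complexes of finitely generated $A$-modules.
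\begin{enumerate}
\item[(1)] $M$ is perfect if and only if all these Chern classes act nilpotently on $M$.
\item[(2)] $\Ext^*_A(M,N)$ is a finitely generated $H$-module.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) If $M$ is perfect, $\Ext^*_A(M,M)$ is bounded, so the classes act nilpotently. For the converse, we use induction on $\sum_j(|\beta_j|-1)$. If this number is zero, $A$ is a polynomial ring and $M$ is perfect.

Otherwise, let $R$ be a factor whose weight has height $n\ge2$. For a proper subset $J$, restrict $M$ from $R$ to $R_J$, keeping the other factors. Consider the summand belonging to one algebra $R_{\gamma_1}\otimes\dots\otimes R_{\gamma_m}$ in $R_J$. The Chern classes generate a commutative subring of its $\Ext$ algebra. By \eqref{eq:whitney}, we have $c^{\gamma_1}(t)\cdots c^{\gamma_m}(t)=1$ modulo every prime ideal of this subring. Thus each $c^{\gamma_j}(t)$ equals $1$ modulo every prime ideal, and its coefficients of positive degree are nilpotent. By induction, the restriction of $M$ is perfect.

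Induction of modules and twisting by automorphisms preserve perfect complexes. So the cone of $(c_{n-1})_M$ is perfect by Theorem \ref{thm:chern}(2). By the octahedral axiom, the cone of each power of $(c_{n-1})_M$ is perfect. Some power is zero, and its cone has $M[1]$ as a summand. Hence $M$ is perfect.

(2) List the Chern classes as $\chi_1,\dots,\chi_m$. Put $M_0=M$, and let $M_j$ be the cone of $\chi_j$ acting on $M_{j-1}$. Then $\chi_j^2$ acts by zero on $M_j$, and a class which is nilpotent on $M_{j-1}$ is nilpotent on $M_j$. By (1), $M_m$ is perfect. Therefore $\Ext^*_A(M_m,N)$ is finitely generated over $H$.

The long exact sequence embeds $\Ext^*_A(M_{j-1},N)/\chi_j\Ext^*_A(M_{j-1},N)$ in a shift of $\Ext^*_A(M_j,N)$. The ring $H$ is noetherian, $\chi_j$ has positive degree, and these graded modules are bounded below. So the graded Nakayama lemma carries finite generation from $M_j$ to $M_{j-1}$.
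\end{proof}

\begin{corollary}\label{cor:fg}
Let $|\nu|=n$ and let $M$ be a finitely generated $R_\nu$-module.
\begin{enumerate}
\item[(1)] $\HH^*(R_\nu)$ is a finitely generated algebra.
\item[(2)] If $\Ext^j(M,M)=0$ for all large $j$, then $M$ has a finite projective resolution.
\item[(3)] Suppose that $M$ is graded. Let $b_j$ be the number of indecomposable summands in the $j$-th term of its minimal graded projective resolution. Then
$$\prod_{k=1}^{n-1}(1-t^{2k})\sum_{j\ge0}b_jt^j\in\mathbb Z[t].$$
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Theorem \ref{thm:fg}(2) to $A=R_\nu\otimes R_\nu^{\mathrm{op}}$ and $M=N=R_\nu$. Part (2) follows from Theorem \ref{thm:fg}(1). In (3), we have $b_j=\dim\Ext^j(M,N)$, where $N$ is the sum of the finitely many graded simple modules, taken up to shift. The ring $Z$ acts on $N$ through a finite dimensional quotient. So $\Ext^*(M,N)$ is finitely generated over $\kk[c_1,\dots,c_{n-1}]$.
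\end{proof}

\subsection{Support varieties}

Let $M$ be a nonzero finite dimensional $R_\nu$-module and put $E(M)=\Ext^*_{R_\nu}(M,M)$. Define $V(M)\subset\bar\kk^{\,n-1}$ as the zero set of the kernel of
$$\kk[c_1,\dots,c_{n-1}]\to E(M).$$
We identify a point $(a_1,\dots,a_{n-1})$ with the polynomial $1+\sum_ka_kt^k$.

The \emph{complexity} $\cx M$ is the least integer $d\ge0$ such that $\dim\Ext^j(M,N)=O(j^{d-1})$ for all finite dimensional $N$. Each $\Ext^*(M,N)$ is finitely generated over the image of the map above, and $E(M)$ contains that image. Hence
\begin{equation}\label{eq:cx}
\cx M=\dim V(M),
\end{equation}
and $\cx M$ can be computed with $N=M$ alone. By Theorem \ref{thm:fg}(1), $M$ has a finite projective resolution if and only if $V(M)=\{1\}$.

\section{Construction of the Chern classes}\label{sec:construction}

In this section, $R=R_\nu$ and $n=|\nu|$. The left and right actions of $Z$ agree on all bimodules that we construct.

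\subsection{Two complexes of bimodules}

Put $C_J=R\otimes_{R_J}R$. The \emph{Coxeter complex} $C$ has terms
$$C_j=\bigoplus_{|J|=n-1-j}C_J\qquad(0\le j\le n-1).$$
Its differential consists of the natural maps $C_J\to C_{J\cup\{r\}}$, with signs $(-1)^{\#\{p\notin J\,\mid\, p<r\}}$. Thus $C_0=R$. Let $\Omega=\Omega_\nu\subset C_\emptyset$ be the kernel of the differential on $C_{n-1}$. For $n=1$, this means $\Omega=R$.

\begin{lemma}\label{lem:cox}
The homology of $C$ is $\Omega$, in degree $n-1$. The bimodule $\Omega$ is isomorphic to $R$ with the left action twisted by the automorphism $\sigma$ given by
$$\sigma(f)=w_0(f)\quad(f\in\Pol),\qquad\sigma(\tau_r)=-\tau_{n-r}.$$
In particular, $\Omega\otimes_R\Omega\cong R$.
\end{lemma}

\begin{proof}
Filter the right $R$-module $C_J=\bigoplus_{w\in W^J}\tau_w\otimes R$ by $\ell(w)$. By (F1), the map $C_J\to C_{J\cup\{r\}}$ lowers the filtration degree of $\tau_w\otimes1$ if $r$ is a right descent of $w$. Otherwise it sends this basis element to the one of the same name. So $\operatorname{gr}C$ is a direct sum over $w\in W$ of Koszul complexes, indexed by the subsets of the set of right ascents of $w$. Such a complex is exact unless $w=w_0$. This proves the first assertion. It also shows that taking the coefficient of $\tau_{w_0}$ is an isomorphism of right modules $\Omega\to R$.

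Let $\omega=\sum_w\tau_w\otimes u_w$ be the element of $\Omega$ with $u_{w_0}=1$. Define an algebra endomorphism $\sigma$ by $a\omega=\omega\sigma(a)$. Comparing coefficients of $\tau_{w_0}$ and using (F1) and (F2), we get $\sigma(f)=w_0(f)$ and $\sigma(\tau_r)=u_{s_rw_0}$.

Now $s_rw_0=w_0s_{n-r}$ is the unique longest element of $W^{\{n-r\}}$. By (F1), its coefficient in the image of $\omega$ in $C_{\{n-r\}}$ is $\tau_{n-r}+u_{s_rw_0}$. This image is zero. Hence $\sigma(\tau_r)=-\tau_{n-r}$ and $\sigma^2=1$.
\end{proof}

The inclusion of $C_0$ defines the \emph{Euler class}
$$\varepsilon:R\to C\simeq\Omega[n-1].$$

Let $\Omega_J\subset R_J\otimes_\Pol R_J$ be the bimodule which equals $\Omega_{\beta_1}\otimes\dots\otimes\Omega_{\beta_l}$ on the factor $R_{\beta_1}\otimes\dots\otimes R_{\beta_l}$ of $R_J$. Put
$$D_J=R\otimes_{R_J}\Omega_J\otimes_{R_J}R.$$
By flatness, $D_J=\bigcap_{r\in J}\ker(C_\emptyset\to C_{\{r\}})$. Define a complex $D=D^\nu$ by $D_k=\bigoplus_{|J|=k}D_J$. Its differential $\partial$ consists of the inclusions $D_J\subset D_{J\setminus\{r\}}$, with signs $(-1)^{\#\{p\in J\,\mid\, p<r\}}$.

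\begin{lemma}\label{lem:perm}
The multiplication map $D_0=R\otimes_\Pol R\to R$ makes $D$ a resolution of $R$.
\end{lemma}

\begin{proof}
By the proof of Lemma \ref{lem:cox}, $\Omega_J$ is freely generated as a right $R_J$-module by an element $\omega_J$ with leading term $\tau_{w_J}\otimes1$, where $w_J$ is the longest element of $W_J$. So the $\tau_u\omega_J$ with $u\in W^J$ form a right $R$-basis of $D_J$. For the filtration induced from $C_\emptyset$, it follows that $\operatorname{gr}D_J$ is the sum of those $\tau_w\otimes R$ for which $J$ consists of right descents of $w$. The summand of $\operatorname{gr}D$ indexed by $w$ is therefore exact unless $w=1$. Thus the only homology is $H_0(D)$, which is free on $1\otimes1$. Multiplication kills each $D_{\{r\}}$ and sends $1\otimes1$ to $1$.
\end{proof}

\subsection{Labelled strands}

Fix a word $(i_1,\dots,i_n)\in I^\nu$. We regard $1,\dots,n$ as labels, where the label $a$ has color $i_a$. Put $O=\kk[y_1,\dots,y_n]$ and let $\KK$ be its field of fractions. An element $w\in W$ is viewed as the ordering $w(1),\dots,w(n)$ of the labels. It defines a homomorphism
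$$\mathrm{ev}_w:\Pol\to O,\qquad x_r\mapsto y_{w(r)},\quad e(i_{w(1)},\dots,i_{w(n)})\mapsto1.$$
These homomorphisms agree on $Z$. They identify $Z$ with the invariants in $O$ of the color preserving permutations. So $O$ is a free $Z$-module with a basis containing $1$. The $\mathrm{ev}_w$ embed $\Pol\otimes_ZO$ in $\prod_wO$, and give
$$\Pol\otimes_Z\KK=\bigoplus_{w\in W}\KK e_w$$
with orthogonal idempotents $e_w$.

For labels $a<b$, put
$$q_{ab}=\begin{cases}y_a-y_b&\text{if }i_a=i_b,\\ Q_{i_ai_b}(y_a,y_b)&\text{otherwise.}\end{cases}$$
Let $F=(F_1,\dots,F_l)$ be an ordered partition of the labels into nonempty blocks. Let $q_F$ be the product of the $q_{ab}$ with $a,b$ in different blocks. Let $J(F)$ be the subset with $W_{J(F)}=S_{|F_1|}\times\dots\times S_{|F_l|}$. Write $w\prec F$ if the ordering $w$ lists $F_1$ first, then $F_2$, and so on. Put $e_F=\sum_{w\prec F}e_w$.

\begin{lemma}\label{lem:sep}
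Let $O'$ be a localization of $O$ in which $q_F$ is invertible, and let a prime denote the base change $-\otimes_ZO'$. Put $J=J(F)$ and let $\beta_j$ be the weight of $F_j$. Then $e_F\in Z_J'$, we have $R'e_FR'=R'$, and
$$e_FR'e_F=e_FR'_J\cong(R_{\beta_1}\otimes\dots\otimes R_{\beta_l})\otimes_{Z_{\beta_1}\otimes\dots\otimes Z_{\beta_l}}O'.$$
Here $Z_{\beta_j}\to O'$ is evaluation at the $y_a$ with $a\in F_j$.
\end{lemma}

\begin{proof}
Let $\lambda:\{1,\dots,n\}\to\{1,\dots,l\}$ have fibers of sizes $|F_j|$. Let $e_\lambda$ be the sum of the $e_w$ with $w(r)\in F_{\lambda(r)}$ for all $r$. For a fixed color $i$, the polynomials $\prod_{a\in F_j,\,i_a=i}(x-y_a)$, $1\le j\le l$, are pairwise comaximal in $O'[x]$. The Chinese remainder theorem, applied to each $x_r$, shows that $e_\lambda\in\Pol'$. The idempotent $e_F$ is one of the $e_\lambda$ and is $W_J$-invariant, so it lies in $Z_J'$. The $O'$-algebra $e_FZ_J'$ is projective of rank one, hence equals $O'$. This gives the last isomorphism.

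Suppose that $\lambda(r)\ne\lambda(r+1)$. Then $\varphi_r^2e_\lambda$ is invertible in $e_\lambda\Pol'$, because it is invertible in the integral extension $e_\lambda\prod_wO'$. Since $\varphi_re_\lambda=e_{\lambda s_r}\varphi_r$, all the $e_\lambda$ generate the same two-sided ideal. Their sum is $1$, so $R'e_FR'=R'$.

In the same way, $x_r-x_{r+1}$ is invertible on the part of $e_\lambda$ where the two colors agree. Hence $\tau_re_\lambda\in\varphi_r\Pol'+\Pol'$. A reduced expression of $u\in W^J$ only exchanges strands from different blocks. By induction on the length, we obtain
$$R'e_F=\sum_{u\in W^J}\varphi_ue_FR'_J.$$
As $e_F\varphi_ue_F=0$ for $u\ne1$, we get $e_FR'e_F=e_FR_J'$.
\end{proof}

By Lemma \ref{lem:sep}, multiplication maps the summand $R'e_F\otimes_{R'_J}e_FR'$ of $C_J'$ isomorphically onto $R'$. Let $[F]$ be the preimage of $1$. It commutes with $R'$ and lies in $C_J\otimes_ZO[q_F^{-1}]$. With $R_\KK=R\otimes_Z\KK$, we have
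\begin{equation}\label{eq:generic}
C\otimes_Z\KK=\bigoplus_FR_\KK[F],\qquad d[F]=\sum_{p=1}^{l-1}(-1)^{p-1}[F^{(p)}],
\end{equation}
where $F^{(p)}$ is obtained by merging $F_p$ and $F_{p+1}$. An ordering $w$ is a partition into single labels, and \eqref{eq:generic} gives
\begin{equation}\label{eq:omega}
\Omega\otimes_Z\KK=R_\KK\sum_{w\in W}\sgn(w)[w].
\end{equation}

\subsection{Residues}

For a prime ideal $\fp\subset O$, let $\Gamma(\fp)$ be the graph on the labels with an edge $\{a,b\}$ whenever $q_{ab}\in\fp$. Each $q_{ab}$ is monic in each of its two variables, up to a nonzero scalar. So along an edge, the images of $y_a$ and $y_b$ in $O/\fp$ are algebraic over each other. Counting transcendence degrees, we get
\begin{equation}\label{eq:height}
\operatorname{ht}\fp\ge n-\#\{\text{components of }\Gamma(\fp)\}.
\end{equation}
The primes for which $\Gamma(\fp)$ has at most $n-k$ components form a closed set, stable under the color preserving permutations. It is the preimage of a closed set
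$$X_k=X_k^\nu\subset\operatorname{Spec}Z,$$
which has codimension at least $k$ by \eqref{eq:height}.

We compute local cohomology $\RG_X$ by tensoring with the extended \v Cech complex, so it applies to bimodules. If $B$ is free over $Z$ and $X$ has codimension at least $k$, then $H^j_X(B)=0$ for $j<k$. Hence there is a canonical morphism
\begin{equation}\label{eq:can}
\mathrm{can}:H^k_X(B)[-k]\to\RG_XB\to B.
\end{equation}
In this situation, $H^k_X(B)$ embeds in the product of its localizations at the primes of height $k$ in $X$. This follows from the minimal injective resolution of the regular ring $Z$, and the same is true over $O$.

\begin{proposition}\label{prop:res}
There is a bimodule homomorphism
$$t_\nu:\Omega\to H^{n-1}_{X_{n-1}}(R)$$
such that $\mathrm{can}\circ t_\nu:\Omega\to R[n-1]$ equals $\Omega\otimes_R\varepsilon$, under an isomorphism $\Omega\otimes_R\Omega\cong R$. For $n=1$, we take $t_\nu=\mathrm{id}$.
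\end{proposition}

\begin{proof}
Let $n\geq2$ and put $X=X_{n-1}$. It suffices to factor $\varepsilon$ through $\RG_XC\to C$. Indeed, $\RG_XC\simeq(\RG_X\Omega)[n-1]$ has no cohomology in negative degrees. A morphism from $R$ to it therefore comes from a bimodule map $R\to H^{n-1}_X(\Omega)$. Tensoring that map with $\Omega$ gives $t_\nu$.

Choose $m\geq1$ such that $q_F^m[F]\in C\otimes_ZO$ for all $F$. Let $K$ be the free $O$-module spanned by the $q_F^m[F]$ with $1\in F_1$. Since $q_{F^{(p)}}$ divides $q_F$, it is a subcomplex of $C\otimes_ZO$ by \eqref{eq:generic}. Its elements commute with $R$, and $K_0=O$. Choose a $Z$-linear map $O\to Z$ sending $1$ to $1$. Then $\varepsilon$ is the composite of the maps of bimodule complexes
$$R\to R\otimes_ZK\to C\otimes_ZO\to C.$$
So it is enough to show that the homology of $K$ is supported on $X$. Equivalently, $K$ should become exact when we invert $q_{(S,S')}$, for any partition of the labels into two nonempty sets $S,S'$.

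Introduce independent variables $\xi_{ab}$. Let $K^{\mathrm u}$ be the complex of free $\kk[\xi_{ab}]$-modules defined like $K$, with $\xi_{ab}$ in place of $q_{ab}^m$. Then $K$ is a base change of $K^{\mathrm u}$. Invert the $\xi_{ab}$ which join $S$ to $S'$, and take the part of a fixed multidegree $\mu$. If it is nonzero, consider the graph whose edges are the pairs $\{a,b\}$ which lie inside $S$ or inside $S'$ and satisfy $\mu_{ab}=0$. This graph has $g\ge2$ components. The part of degree $\mu$ has a basis indexed by those $F$ with $1\in F_1$ whose blocks are unions of components.

Such an $F$ is determined by the chain
$$F_l\subset F_{l-1}\cup F_l\subset\dots\subset F_2\cup\dots\cup F_l$$
of nonempty sets of components not containing $1$. Thus the part of degree $\mu$ is the augmented chain complex of the barycentric subdivision of a simplex with $g-1$ vertices, and it is exact. So the localized $K^{\mathrm u}$ is a bounded exact complex of free modules. It is contractible, and stays exact after base change.
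\end{proof}

Fix a choice of $t_\beta$ for every weight $\beta$. Let $|J|=k$. Let $X_J\subset\operatorname{Spec}Z_J$ be the closed set which equals $\prod_jX^{\beta_j}_{|\beta_j|-1}$ on the component belonging to $(\beta_1,\dots,\beta_l)$. It maps into $X_k$. The external product in local cohomology gives homomorphisms of $R_J$-bimodules
$$\Omega_J\xrightarrow{\ t_{\beta_1}\boxtimes\dots\boxtimes t_{\beta_l}\ }H^k_{X_J}(R_J)\to H^k_{X_k}(R_J)\to H^k_{X_k}(R).$$
Their composite extends to a homomorphism of $R$-bimodules $D_J\to H^k_{X_k}(R)$. Summing over $J$, we obtain
$$f_k=f_k^\nu:D_k\to H^k_{X_k}(R).$$

\begin{proposition}\label{prop:cocycle}
We have $f_k\partial=0$ on $D_{k+1}$.
\end{proposition}

\begin{proof}
\textbf{(1)} We first reduce to $k=n-2$. Let $|J|=k+1$. It suffices to evaluate $f_k\partial$ on each $\Omega_{\beta_1}\otimes\dots\otimes\Omega_{\beta_l}\subset\Omega_J$. Removing an element of $J$ splits one of the $l$ blocks. Up to a common sign, the terms which split the $j$-th block add up to the image of
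$$t_{\beta_1}\boxtimes\dots\boxtimes\big(f^{\beta_j}_{|\beta_j|-2}\,\partial\big)\boxtimes\dots\boxtimes t_{\beta_l}.$$
So we may assume that $k=n-2$. Then $D_{k+1}=\Omega$.

\textbf{(2)} We may check the vanishing after base change to $O'=O_\fp$, where $\fp$ is a prime of height $n-2$ lying over $X_{n-2}$. By \eqref{eq:height}, $\Gamma(\fp)$ has exactly two components $S$ and $T$. Put $F=(S,T)$ and $G=(T,S)$. Then $q_F=q_G$ is invertible in $O'$, so Lemma \ref{lem:sep} applies to $F$ and $G$. The target of $f_k$ becomes $H^k_\fp(R')$.

Let $|J|=n-2$. Every prime of $Z'_J$ is the inverse image of a prime $\mathfrak q\subset\fp$ under some $\mathrm{ev}_w$. It lies over $X_J$ only if both segments of $w$ determined by $J$ are connected in $\Gamma(\mathfrak q)$. Since $\Gamma(\mathfrak q)$ is a subgraph of $\Gamma(\fp)$, this forces $w\prec F$ or $w\prec G$. Therefore $H^k_{X_J}(R_J)'$ is supported on the summands of $Z_J'$ given by $e_F$ and $e_G$, as far as these belong to $J$.

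It follows that $f_k$ factors through the projection of $D_k'$ to $D_F\oplus D_G$, where
$$D_F=R'e_F\otimes_{R'_{J(F)}}\Omega'_{J(F)}\otimes_{R'_{J(F)}}e_FR'\ \subset\ R'e_F\otimes_{\Pol'}e_FR'$$
and $D_G$ is defined in the same way. For $\xi\in\Omega'$, let $\xi_F$ and $\xi_G$ be its projections under the inclusions of $\Omega'$ in $D'_{J(F)}$ and $D'_{J(G)}$. Put $a=|S|-1$ and $b=|T|-1$. Then
\begin{equation}\label{eq:two}
f_k\partial\xi=(-1)^af_k(\xi_F)+(-1)^bf_k(\xi_G).
\end{equation}

\textbf{(3)} Let $u\in W$ exchange the two blocks, and put $\varphi=\varphi_ue_F\in e_GR'e_F$. By Lemma \ref{lem:phi}(3), it has an inverse $\varphi^{-1}\in e_FR'e_G$. By Lemma \ref{lem:phi}(1),(2), conjugation by $\varphi$ is the isomorphism $e_FR'e_F\to e_GR'e_G$ which exchanges the two tensor factors in Lemma \ref{lem:sep}. Hence
$$\Phi(x\otimes y)=x\varphi^{-1}\otimes\varphi y$$
restricts to an isomorphism of $R'$-bimodules $D_F\to D_G$. On $\eta\in e_F\Omega'_{J(F)}$, it is given by $\Phi(\eta)=\varphi^{-1}\eta^{\mathrm{flip}}\varphi$. Exchanging the factors of an external product of local cohomology classes of degrees $a$ and $b$ introduces the sign $(-1)^{ab}$. Thus
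$$f_k\Phi=(-1)^{ab}f_k\quad\text{on }D_F.$$

On the other hand, \eqref{eq:omega} gives $\xi=g\sum_w\sgn(w)[w]$ with $g\in R_\KK$. The element $\xi_F$ is the part of this sum with $w\prec F$, and similarly for $G$. The map $\Phi$ sends $[w]$ to $[w']$, where $w'$ is obtained by exchanging the two segments of $w$. As $D_G$ is torsion free over $O'$, we get
$$\xi_G=(-1)^{(a+1)(b+1)}\Phi(\xi_F).$$
Hence $f_k(\xi_G)=(-1)^{a+b+1}f_k(\xi_F)$, and the two terms in \eqref{eq:two} cancel.
\end{proof}

\subsection{The proof of Theorem \ref{thm:chern}}

By Proposition \ref{prop:cocycle}, $f_k$ is a chain map of degree $2k$ from $D$ to the complex $H^k_{X_k}(R)[-k]$. Using Lemma \ref{lem:perm} and \eqref{eq:can}, define
$$c_k:\ R\simeq D\xrightarrow{\ f_k\ }\big(H^k_{X_k}(R)[-k]\big)[2k]\xrightarrow{\ \mathrm{can}\ }R[2k].$$
The map $f_0$ is multiplication, so $c_0=1$.

\textbf{(1)} Let $\nu=\alpha+\beta$. Placing subsets side by side gives a chain map $D^\alpha\otimes D^\beta\to D^\nu$ which lifts the inclusion $R_\alpha\otimes R_\beta\to R_\nu$. By the definition of $f_k$, its composite with $f^\nu_k$ is the sum over $a+b=k$ of the maps
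$$D^\alpha_a\otimes D^\beta_b\xrightarrow{\ f^\alpha_a\boxtimes f^\beta_b\ }H^k_{X_a^\alpha\times X_b^\beta}(R_\alpha\otimes R_\beta)\to H^k_{X^\nu_k}(R_\nu).$$
The morphisms \eqref{eq:can} are compatible with external products and with enlarging the support. The chain maps $f_a^\alpha$ and $f_b^\beta$ have even degree, so no sign arises in their tensor product. Thus the term indexed by $(a,b)$ represents the image of $c_a\boxtimes c_b$. This proves (1).

\textbf{(2)} We have $D_{n-1}=\Omega$ and $f_{n-1}=t_\nu$. By Proposition \ref{prop:res}, $c_{n-1}$ is, up to sign, the composite of the projection $R\simeq D\to\Omega[n-1]$ with a shift of $\Omega\otimes_R\varepsilon$. The cone of the first map is built from the $D_J$ with $J$ proper. The cone of the second is built from the $\Omega\otimes_RC_J$ with $J$ proper. By Lemma \ref{lem:cox}, these bimodules have the required form. The octahedral axiom gives (2).\qed

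\section{Projective resolutions of real simple modules}

In this section, the KLR algebras are symmetric. The modules $L$, $M$ and $N$ are graded, finite dimensional and nonzero.

\subsection{Real simple modules and convolution}

The following theorem is the main result of the paper.

\begin{theorem}\label{thm:real}
Let $L$ be a simple $R_\nu$-module such that $L\circ L$ is simple. Then $L$ has projective dimension $|\nu|$.
\end{theorem}

The same method determines the support of a convolution.

\begin{theorem}\label{thm:tensor}
The kernel of the algebra homomorphism
$$E(M)\otimes E(N)\to E(M\circ N)$$
consists of nilpotent elements. Moreover,
$$V(M\circ N)=\{fg\mid f\in V(M),\ g\in V(N)\}$$
and $\cx(M\circ N)=\cx M+\cx N$.
\end{theorem}

Both theorems are proved in Section \ref{sub:proofs}.

\subsection{Spectral parameters}

Let $z$ be an indeterminate of degree $2$. Since the $Q_{ij}$ depend only on $u-v$, the substitution $x_r\mapsto x_r+z$ defines a $\kk[z]$-algebra automorphism of $R_\alpha[z]$. Let $M_z$ be the twist of $M[z]$ by it (\cite{KKK}). For $M$ of weight $\alpha$ and $N$ of weight $\beta$, put
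$$Y=M_z\boxtimes N,\qquad U=\Ind Y=M_z\circ N.$$
Both are free of finite rank over $\kk[z]$. Define
$$E_Y=\Ext^*_{(R_\alpha\otimes R_\beta)[z]}(Y,Y),\qquad E_U=\Ext^*_{R_{\alpha+\beta}[z]}(U,U).$$
Twisting by an automorphism does not change $\Ext$ algebras. So the K\"unneth formula gives
\begin{equation}\label{eq:EY}
E_Y\cong(E(M)\otimes E(N))[z],
\end{equation}
compatibly with specialization at $z=0$.

Specialization also gives an algebra homomorphism $E_U\to E(M\circ N)$. Under the identification $E(M\circ N)=\Ext^*_{R_{\alpha+\beta}[z]}(U,U/zU)$, it is induced by $U\to U/zU$. Hence
\begin{equation}\label{eq:ker}
\ker\big(E_U\to E(M\circ N)\big)=zE_U.
\end{equation}

\begin{lemma}\label{lem:key}
Let $y\in E_Y$. Suppose that $z^s(\Ind(y)-zw)=0$ for some $w\in E_U$ and $s\ge0$. Then the image of $y$ in $E(M)\otimes E(N)$ is nilpotent.
\end{lemma}

\begin{proof}
We first show that $\Ind:E_Y\to E_U\otimes_{\kk[z]}\kk(z)$ is injective. The $x_r$ act nilpotently on $M$ and $N$. Filter $U=\bigoplus_u\tau_uY$ by the length of the shuffle $u$. By (F2), the generalized eigenvalue of $(x_1,\dots,x_n)$ on the layer of $u$ is the corresponding shuffle of $(z,\dots,z,0,\dots,0)$. Its first $|\alpha|$ entries all equal $z$ only for $u=1$. So over $\kk(z)$, the submodule $Y\subset\Res U$ is a generalized eigenspace of $Z_\alpha$, and hence a direct summand. By adjunction, $\Ind$ is injective on $E_Y\otimes_{\kk[z]}\kk(z)$. By \eqref{eq:EY}, $E_Y$ is torsion free, and the claim follows.

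Since $\kk[z]\cong R_{\alpha_i}$, Theorem \ref{thm:fg} applies to $R_{\alpha+\beta}[z]$. So $E_U$ is a finite module over the noetherian ring $H=Z_{\alpha+\beta}[z][c_1,c_2,\dots]$, which acts centrally. Therefore $w$ satisfies an equation
$$w^m+h_1w^{m-1}+\dots+h_m=0\qquad(h_j\in H).$$
By the Whitney formula \eqref{eq:whitney}, the image of $h_j$ in $E_U$ is $\Ind(h'_j)$ for some $h'_j\in E_Y$. Multiply the equation by $z^m$, and use $zw=\Ind(y)$ over $\kk(z)$. The injectivity above gives
$$y^m+zh'_1y^{m-1}+\dots+z^mh'_m=0$$
in $E_Y$. Hence $y^m\in zE_Y$.
\end{proof}

\subsection{The proofs of Theorems \ref{thm:real} and \ref{thm:tensor}}\label{sub:proofs}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Take $M=N=L$, so that $U=L_z\circ L$. By Lemma \ref{lem:phi}(3), the $R$-matrix $\mathsf R:L_z\circ L\to L\circ L_z$ is invertible over $\kk(z)$. As in \cite{KKK}, write $\mathsf R=z^s\mathsf r$ with $s$ maximal. The specialization of $\mathsf r$ at $z=0$ is a nonzero endomorphism of $L\circ L$. Since $L\circ L$ is simple, this endomorphism is a nonzero scalar. The map $\mathsf r$ is homogeneous, so it is an isomorphism by the graded Nakayama lemma.

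Let $u\in\Ext^d(L,L)$ with $d>0$. Let $u_z$ be the self-extension of $L_z$ obtained from $u$ by extending scalars to $\kk[z]$ and twisting. Consider three elements of $E_U$:
$$a=u_z\circ1,\qquad b=1\circ u,\qquad a'=\mathsf r^{-1}(1\circ u_z)\,\mathsf r.$$
Here $\circ$ denotes convolution of morphisms.

The $R$-matrix is a natural transformation of exact functors (Section \ref{sub:int}), so it is natural on derived categories. Therefore $\mathsf R\,(u_z\circ1)=(1\circ u_z)\,\mathsf R$, that is,
$$z^s(a-a')=0.$$
Since $\mathsf r$ specializes to a scalar, $a'$ and $b$ both specialize to $1\circ u$. By \eqref{eq:ker}, we have $a'-b=zw$ for some $w\in E_U$. Thus $z^s(a-b-zw)=0$.

Now $a-b=\Ind(u_z\boxtimes1-1\boxtimes u)$. By Lemma \ref{lem:key}, the element $u\otimes1-1\otimes u$ is nilpotent in $E(L)\otimes E(L)$. Applying the augmentation $E(L)\to\Ext^0(L,L)=\kk$ to the second factor, we see that $u$ is nilpotent. In particular, all Chern classes act nilpotently on $L$. By Theorem \ref{thm:fg}(1), $L$ has finite projective dimension. It equals $|\nu|$ by Lemma \ref{lem:gor}.
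\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tensor}]
Lift an element of the kernel to $y\in E_Y$, using \eqref{eq:EY}. By \eqref{eq:ker}, we have $\Ind(y)\in zE_U$. So the first assertion follows from Lemma \ref{lem:key}.

Let $\mu$ be the map which multiplies a polynomial of degree less than $|\alpha|$ by one of degree less than $|\beta|$, both with constant term $1$. It is homogeneous for positive gradings, and $\mu^{-1}(1)$ is a point. Hence $\mu$ is a finite morphism.

Let $h$ be a polynomial in the Chern classes of $R_{\alpha+\beta}$. By \eqref{eq:whitney} and the first assertion, $h$ is nilpotent on $M\circ N$ if and only if $\mu^*h$ is nilpotent on $M\boxtimes N$. By the K\"unneth formula, this happens if and only if $\mu^*h$ vanishes on $V(M)\times V(N)$. So $V(M\circ N)$ is the closure of $\mu(V(M)\times V(N))$. A finite morphism is closed and preserves dimensions. Together with \eqref{eq:cx}, this gives the remaining assertions.
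\end{proof}

\subsection{Real elements of the dual canonical basis}

Let $\mathbf B^*\subset\mathbf f$ be the basis dual to $\mathbf B$ for Lusztig's bilinear form. An element $b\in\mathbf B^*$ is \emph{real} if $b^2\in v^{\mathbb Z}\mathbf B^*$.

\begin{corollary}\label{cor:integral}
For every symmetric Cartan datum, the real elements of $\mathbf B^*$ belong to $\mathbf f_{\mathcal A}$.
\end{corollary}

\begin{proof}
Take $\kk=\mathbb C$ and the KLR algebras of a quiver. By \cite{KL1,VV,Ro2}, the elements of $\mathbf B^*$ are the classes of the self-dual graded simple modules, and the product in $\mathbf f$ corresponds to convolution. So a real element is the class of a real simple module $L$. By Theorem \ref{thm:real}, its minimal graded projective resolution $P_\bullet$ is finite. Hence $[L]=\sum_j(-1)^j[P_j]\in\mathbf f_{\mathcal A}$.
\end{proof}

The converse of Theorem \ref{thm:real} is false. In finite type, all modules have finite resolutions, while non-real elements of $\mathbf B^*$ exist (\cite{Le}).

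\section{Lusztig's symmetries and complexity}\label{sec:sym}

We return to arbitrary symmetrizable Cartan data.

\subsection{Invariance under $T_i$}

Fix $i\in I$. Let $e(i,*)$ and $e(*,i)$ be the sums of the $e(\bj)$ over the words beginning and ending with $i$, respectively. Put
$${}_iR_\nu=R_\nu/R_\nu e(i,*)R_\nu,\qquad{}^iR_\nu=R_\nu/R_\nu e(*,i)R_\nu.$$
The next lemma is a form of an exact sequence of Kang and Kashiwara (\cite{KK}).

\begin{lemma}\label{lem:ad}
Let $M$ be an $R_\beta$-module with $e(i,*)M=0$. There is an injective homomorphism $\rho:R_{\alpha_i}\circ M\to M\circ R_{\alpha_i}$ whose cokernel is killed by $e(i,*)$.
\end{lemma}

\begin{proof}
By the Mackey filtration (\cite{KL1}), the $e(i,*)$-part of each of the two modules is isomorphic to $R_{\alpha_i}\boxtimes M$. Adjunction gives a homomorphism $\rho$ which is bijective on these parts.

A homomorphism out of $R_{\alpha_i}\circ M$ is determined by its restriction to the $e(i,*)$-part. The leading term of $\varphi_w$ shows that $\mathsf R_{R_{\alpha_i},M}=\rho\,\Ind(g)$, where $g$ is multiplication by the central element $\pm\prod_{r>1,\,i_r=i}(x_1-x_r)$ of $R_{\alpha_i}\otimes R_\beta$. Likewise, $\mathsf R_{M,R_{\alpha_i}}\,\rho=\Ind(g')$ for some endomorphism $g'$ of $R_{\alpha_i}\boxtimes M$. By Lemma \ref{lem:phi}(3), $gg'=g'g$ is multiplication by $\prod_{i_r\ne i}Q_{i,i_r}(x_1,x_r)$. This polynomial in $x_1$ has an invertible leading coefficient. So $g'$ is injective, and hence so is $\rho$.
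\end{proof}

\begin{proposition}\label{prop:emb}
For ${}_iR_\nu$-modules $M$ and $N$, we have
$$\Ext^*_{{}_iR_\nu}(M,N)=\Ext^*_{R_\nu}(M,N).$$
The same holds for ${}^iR_\nu$.
\end{proposition}

\begin{proof}
For each word $\bj$, we construct a module $M(\bj)$ killed by $e(i,*)$, together with a finite projective resolution $P_\bullet$. Its term $P_0$ will be $Re(\bj)$, and its other terms will be sums of modules $Re(\bj')$ with $\bj'$ beginning with $i$.

For the empty word, take $\kk$. To append a letter $j\ne i$, take $M(\bj)\circ R_{\alpha_j}$, with the resolution $P_\bullet\circ R_{\alpha_j}$. To append $i$, take the cokernel of the map $\rho$ in Lemma \ref{lem:ad}. It is resolved by the cone of a lift $R_{\alpha_i}\circ P_\bullet\to P_\bullet\circ R_{\alpha_i}$ of $\rho$, which has the required form.

The terms $P_1$ and $P_0$ show that $M(\bj)={}_iR_\nu e(\bj)$. The form of the higher terms gives $\Ext^{>0}_{R_\nu}({}_iR_\nu,N)=0$. So projective resolutions over ${}_iR_\nu$ compute $\Ext^*_{R_\nu}(-,N)$. The statement for ${}^iR_\nu$ follows by applying $\sigma$.
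\end{proof}

The symmetry $T_i:{}_i\mathbf f\to{}^i\mathbf f$ is categorified by a reflection functor $\mathsf T_i$. It was constructed geometrically in symmetric type (\cite{Ka1,XZ,Ka2}) and algebraically in general (\cite{KKOP}). We use only that it is a $\kk$-linear equivalence, compatible with grading shifts, from the finite dimensional graded ${}_iR_\nu$-modules to the finite dimensional graded ${}^iR_{s_i\nu}$-modules.

\begin{theorem}\label{thm:T}
For every nonzero finite dimensional graded ${}_iR_\nu$-module $M$, the complexity of $\mathsf T_iM$ over $R_{s_i\nu}$ equals the complexity of $M$ over $R_\nu$.
\end{theorem}

\begin{proof}
The graded injective hulls of the simple ${}_iR_\nu$-modules are graded duals of finitely generated projective modules. So they are unions of finite dimensional submodules. Hence graded $\Ext$ groups between finite dimensional modules can be computed in the category of finite dimensional graded modules. The same holds for ${}^iR_{s_i\nu}$. Summing over grading shifts and using Proposition \ref{prop:emb}, we get $E(M)\cong E(\mathsf T_iM)$. By \eqref{eq:cx} and the remark after it, this algebra determines the complexity.
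\end{proof}

Proposition \ref{prop:emb} also shows that $|\nu|-1$ Chern classes are needed in general. Take a symmetric KLR algebra and the weight $\nu=m\alpha_i+\alpha_j$ considered in \cite{XZ}, with $2m\le-a_{ij}$. Then ${}_iR_\nu$ is a polynomial ring in one variable over a cyclotomic nilHecke algebra. It is Morita equivalent to $H^*(\mathrm{Gr}(m,-a_{ij}))[z]$. The cohomology ring of this Grassmannian is a complete intersection with $m$ generators and $m$ decomposable relations. So the simple graded ${}_iR_\nu$-module has complexity $m=|\nu|-1$ over $R_\nu$.

\subsection{Complexity and imaginary roots}

Let $\cx(\nu)$ be the largest complexity of a finite dimensional graded $R_\nu$-module. It is attained by a simple module. Let $\mathcal K$ be the set of nonzero weights $\nu$ with connected support and with $(\alpha_i,\nu)\le0$ for all $i$. Its elements are imaginary roots.

\begin{theorem}\label{thm:bound}
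Let $|\nu|\ge2$. Let $d(\nu)$ be the maximum of $\cx(\alpha)+\cx(\beta)$ over the decompositions $\nu=\alpha+\beta$ with $\alpha,\beta\ne0$. Then
$$\cx(\nu)\le\begin{cases}d(\nu)+1&\text{if }\nu\in\mathcal K,\\ d(\nu)&\text{otherwise.}\end{cases}$$
\end{theorem}

\begin{proof}
Suppose that a module is induced from a finite dimensional graded module over a proper $R_J$. Then it is filtered by modules $L\circ L'$ with $L,L'$ simple of nonzero weight. Convolving resolutions shows that its complexity is at most $d(\nu)$.

By the proof of Theorem \ref{thm:chern}(2), the cone of the top Chern class on a module $M$ is built from such induced modules and their twists by $\sigma$. The long exact sequence therefore bounds
$$\dim\Ext^{j+2|\nu|-2}(M,N)-\dim\Ext^j(M,N)$$
by $O(j^{d(\nu)-1})$, and this difference is eventually zero if $d(\nu)=0$. Hence $\cx(\nu)\le d(\nu)+1$ for every $\nu$.

Now let $\nu\notin\mathcal K$. If the support of $\nu$ is disconnected, split it into two mutually unconnected parts, and write $\nu=\alpha+\beta$ accordingly. Then $\Ind$ is an equivalence, and we are done. Otherwise $(\alpha_i,\nu)>0$ for some $i$. For a simple module $L$, let $\epsilon$ be the largest number of initial letters $i$ in a word $\bj$ with $e(\bj)L\ne0$. We prove $\cx L\le d(\nu)$ by induction on $\epsilon$.

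If $\epsilon=0$, then $L$ is a module over a cyclotomic quotient $R^\Lambda_\nu$ with $\Lambda(h_i)=0$ and with $\Lambda(h_j)$ large for $j\ne i$. Put $N=e(*,i)L$, viewed as an $R_{\nu-\alpha_i}$-module. We use two results of \cite[Sections 4 and 5]{KK}. First, the cyclotomic induction $F_i^\Lambda N$ fits into an exact sequence
$$0\to R_{\alpha_i}\circ N\to N\circ R_{\alpha_i}\to F_i^\Lambda N\to0.$$
Second, since $(\Lambda-\nu)(h_i)<0$, the module $L$ is a direct summand of $F_i^\Lambda N$. Convolving a resolution of $N$ with the projective module $R_{\alpha_i}$, we get $\cx L\le\cx N\le d(\nu)$.

If $\epsilon>0$, let $L(i)$ be the graded simple $R_{\alpha_i}$-module. By \cite[Section 3.2]{KL1} and \cite{KL2}, $L$ is the head of $L(i)^{\circ\epsilon}\circ L'$ for a simple $L'$, and all other composition factors have smaller $\epsilon$. This convolution is induced from a proper $R_J$. So the induction hypothesis gives $\cx L\le d(\nu)$.
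\end{proof}

In finite type, $\mathcal K$ is empty, so $\cx(\nu)=0$ for all $\nu$. With Lemma \ref{lem:gor}, this recovers the theorem of Kato and McNamara that $R_\nu$ has graded global dimension $|\nu|$. In affine type, $\mathcal K$ consists of the positive multiples of the null root $\delta$. If $m$ is the largest integer with $m\delta\le\nu$, induction gives $\cx(\nu)\le\max(2m-1,0)$.

\end{document}
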